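# Small-time global stabilization of the Navier–Stokes equations with no-slip walls by a stationary localized feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Navier–Stokes equations in a smooth bounded domain of dimension two or three. The no-slip condition holds on the whole boundary, and a force acts in an arbitrary non-empty open set. For each $T>0$ we construct a continuous feedback law, depending only on the present velocity field, which makes the rest state stable and brings every $H^1$ initial datum to rest before time $T$, along a unique global strong solution. The proof adapts the strategy of [LSZ], in which a fast auxiliary potential flow flushes the fluid and vanishing moment conditions neutralize the boundary layer. Here the moments are multipole moments, and they make the auxiliary flow exponentially small at the wall. The timing of the successive flushes is stored in the velocity field itself, inside the control zone.

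## 1. Introduction and main result

### 1.1. Setting

Let $d\in\{2,3\}$, let $\Omega\subset\mathbb R^d$ be a smooth bounded connected open set, and let $\omega\subset\Omega$ be open and non-empty. We denote by $H$ and $V$ the closures in $L^2$ and in $H^1_0$ of the smooth compactly supported divergence-free fields. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the scalar product and the norm of $L^2(\Omega)$, $|\cdot|_p$ for the norm of $L^p(\Omega)$, and $\|u\|:=|\nabla u|$. Elements of $L^2(\omega)$ are extended by zero.

Given a map $K:V\to L^2(\omega)^d$, the closed-loop system is
$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=K(u)\quad\text{and}\quad \operatorname{div}u=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,\\
u=u_0&\text{at }t=0 .
\end{cases}\tag{1.1}
$$
A solution is called *strong* if it is continuous in time with values in $V$, and locally square integrable in time with values in $H^2(\Omega)$.

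### 1.2. Main result: small-time global stabilization

**Theorem 1.1.** *Let $T>0$. There is a continuous map $K:V\to L^2(\omega)^d$, with $K(0)=0$, bounded on bounded sets and locally Lipschitz on $V\setminus\{0\}$, with the following properties.*

1. *For every $u_0\in V$, the system (1.1) has a unique strong solution on $[0,+\infty)$.*
2. *This solution satisfies $u(t)=0$ for all $t\ge T$.*
3. *For every $\eta>0$ there is $\eta'>0$ such that $\|u_0\|\le\eta'$ implies $\|u(t)\|\le\eta$ for all $t\ge0$.*

The stabilization of the Navier–Stokes equations by a localized feedback is well understood near a given solution. We refer to [BT, BRS] for exponential stabilization, and to [CGPP] for recent work on rapid stabilization. The closest result to Theorem 1.1 is due to Xiang [X], who obtained extinction in any prescribed time in dimension two, for small data, with a time-periodic law. For arbitrary data, Coron and Xiang [CX] achieved small-time stabilization of the viscous Burgers equation, with time-varying laws and three scalar controls. For the two-dimensional Euler equations, Coron [C3] obtained global asymptotic stabilization.

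To our knowledge, small-time global stabilization has remained open for the Navier–Stokes equations, even in dimension two and with time-varying laws. Theorem 1.1 settles it in dimensions two and three, with a stationary law.

**Remark 1.2.** When $d=3$, the first assertion says that the feedback prevents blow-up for all data. The time $T$ does not depend on $u_0$, and no condition is placed on the position of $\omega$ or on the topology of $\Omega$.

**Remark 1.3.** Theorem 1.1 contains an open-loop statement, the small-time global null controllability asked for by J.-L. Lions. This is known for Navier conditions [CMS, LSZ]. For the no-slip condition it was obtained in [CMSZ, LSZ2] with the help of a small force distributed in the whole domain. We claim no priority for the open-loop statement on its own, and it would not suffice here: already in finite dimension, controllability does not imply the existence of a continuous stationary stabilizing law [Br, C1]. We need controls which serve a whole ball of data, tolerate perturbations, and can be switched off continuously. We construct them from scratch in Theorem 2.3.

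**Remark 1.4.** The law $K$ uses the whole velocity field, and the proof gives no useful bound on its size for large data. We only treat the rest state.

### 1.3. Organization of the paper

Section 2 reduces Theorem 1.1 to a local result, Theorem 2.2, and a global one, Theorem 2.3. The auxiliary flows are built in Section 3, and the remainder is estimated in Section 4. Theorem 2.3 is proved in Section 5, and the feedback law is assembled in Section 6. Theorem 2.2 is proved in Appendix A.

## 2. Scheme of proof of Theorem 1.1

### 2.1. Reduction to a system with memory

Fix a ball $B_0$ with $\overline{B_0}\subset\omega$, and two $L^2$-orthonormal divergence-free fields $e_1,e_2\in C_c^\infty(B_0)$. The set $\Omega':=\Omega\setminus\overline{B_0}$ is connected. Fix also a ball $\omega'\subset\omega\cap\Omega'$.

Let $H_0$ be the orthogonal complement of $\{e_1,e_2\}$ in $H$, let $V_0:=V\cap H_0$, and let $\Pi$ be the orthogonal projection of $L^2(\Omega)^d$ onto $H_0$. We work with the reduced system
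$$
\partial_ty+\Pi(y\cdot\nabla y-\Delta y)=\Pi f,\qquad y(t)\in V_0 .\tag{2.1}
$$
The operator $A_0:=-\Pi\Delta$, with domain $V_0\cap H^2$, differs from the Stokes operator by a bounded operator of finite rank. The classical local theory of strong solutions therefore applies. We have the usual energy identity, and
$$
\frac d{dt}\|y\|^2+|A_0y|^2\le C\big(|y|_6^4\|y\|^2+|f|^2\big)\le C_0\big(\|y\|^6+|f|^2\big).\tag{2.2}
$$
In particular, for $f$ bounded in $L^2(\Omega)$, a strong solution persists as long as its space-time $L^6$ norm is finite.

The two components removed from $u$ can be given any dynamics.

**Lemma 2.1.** *Let $f:V_0\times\mathbb R^2\to L^2(\omega)^d$ and $Z:V_0\times\mathbb R^2\to\mathbb R^2$. For $u\in V$ set $y:=\Pi u$, $m:=(\langle u,e_1\rangle,\langle u,e_2\rangle)$, $w:=u-y$, and*
$$
K(u):=f+\sum_{i=1}^2\big(Z_i+\langle y\cdot\nabla y-\Delta y-f,e_i\rangle\big)e_i+w\cdot\nabla y+y\cdot\nabla w+w\cdot\nabla w-\Delta w,\tag{2.3}
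$$
*where $f$ and $Z$ are evaluated at $(y,m)$. Then $K(u)\in L^2(\omega)^d$, and $u$ is a strong solution of (1.1) if and only if $y$ is a strong solution of (2.1) with force $f(y,m)$ and $m'=Z(y,m)$.*

*Proof.* The field $w=m_1e_1+m_2e_2$ is smooth and supported in $B_0$. Insert $u=y+w$ in (1.1), and project onto $H_0$, $e_1$ and $e_2$. ∎

It thus suffices to stabilize the pair $(y,m)$. We write $m=(\theta,\sigma)$. The variable $\theta$ will be a clock and $\sigma$ a switch.

### 2.2. The two ingredients

The first ingredient is a local stabilizer. It comes with a function $\mu$ which is large when $y$ is small.

**Theorem 2.2.** *Let $T_0\in(0,1]$. There are:*

- *a number $\delta>0$;*
- *a function $\mu$, locally Lipschitz on $V_0\setminus\{0\}$, with $\mu(y)\to\mu(0):=+\infty$ as $\|y\|\to0$;*
- *locally Lipschitz maps $g$ and $f_{\rm loc}$ on $(V_0\times\mathbb R^2)\setminus\{0\}$, with values in $[T_0^{-1/2},\infty)$ and in the unit ball of $L^2(\omega)^d$, such that $f_{\rm loc}$ and $g^2m$ are bounded on bounded sets and tend to $0$ at the origin, where they are extended by $0$;*

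*for which the following holds.*

(a) *$\mu(y)\ge0$ implies $\|y\|\le1$; $\mu(y)\ge2$ implies $\|y\|\le\delta$; and $\|y\|\le2\delta$ implies $\mu(y)\ge1$.*

(b) *Let $m$ be any continuous function of time, and let $y$ solve (2.1) with $f=f_{\rm loc}(y,m)$. The sets $\{\mu\ge j\}$, $0\le j\le4$, are forward invariant. If $\mu(y(0))\ge0$, then $\mu(y(t))\ge4$ for $t\ge2T_0$.*

(c) *Suppose moreover that $m'=-g^2(1+|m|)m$ and $\mu(y(0))\ge4$. Then $(y,m)=0$ for $t\ge2T_0$. The origin is stable for this system, and the only solution starting from it is zero.*

The second ingredient is global. Given $\tau>0$, a *program* is a smooth compactly supported map $(s,t)\mapsto F(s,t,\cdot)$ from $(0,1]\times(0,\tau/2)$ to the continuous affine maps $L^6(\Omega)^d\to L^4(\Omega)^d$. It is extended by zero. It is *localized* if the fields $F(s,t,y)$ vanish outside $\omega$.

**Theorem 2.3.** *Let $R,\delta,\tau_0>0$. There are $\tau\in(0,\tau_0]$, $M\ge R$ and a localized program $F$ with the following property. Let $s\in[0,1]$, $y_0\in V_0$ with $\|y_0\|\le R$, and let $h$ be in the unit ball of $L^\infty(0,\tau;L^2(\Omega))$. Then the strong solution of (2.1) with $f=F(s,t,y)+h$ and $y(0)=y_0$ exists on $[0,\tau]$, satisfies $\|y(t)\|<M$, and*
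$$
\|y(\tau)\|\le\delta\quad\text{if }s=1,\qquad\qquad\|y(\tau)\|\le\|y_0\|+\delta\quad\text{if }s<1 .
$$

In Section 6 the clock runs through a sequence of such programs, with $R\to\infty$ and summable durations, until one of them succeeds.

### 2.3. Drifts and the return method

We use the return method [C2]. Let $\mathcal C(v)$ be the matrix $(\partial_jv_i-\partial_iv_j)_{ij}$, so that $v\cdot\nabla v=\mathcal C(v)v+\nabla|v|^2/2$. For an open set $O\subset\Omega'$, let $\mathcal D(O)$ be the space of fields $\operatorname{div}\Xi=(\sum_j\partial_j\Xi_{ij})_i$, where $\Xi\in C_c^\infty(O)$ is an antisymmetric matrix. These fields are divergence free.

A *drift in $O$* is a field $U(s,t,x)=\operatorname{div}\Xi$, with $\Xi$ antisymmetric, smooth and compactly supported in $(0,1]\times(0,\tau/2)\times O$. Its flow is denoted by $\Phi(s,t,\cdot)$. We introduce the auxiliary system
$$
\partial_tv+\Pi\big(\mathcal C(v)(v+U)-\Delta v\big)=\Pi f,\qquad v(t)\in V_0,\qquad v(0)=y_0 ,\tag{2.4}
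$$
in which the vorticity is carried by $v+U$. If $W$ is a drift in $\Omega'$, then $v$ solves (2.4) if and only if $v+W$ solves the same system with drift $U-W$ and force
$$
f+\partial_tW+\mathcal C(W)(v+U)-\Delta W .\tag{2.5}
$$

For a vector field $q$, set
$$
Dq:=\nabla\operatorname{div}q-\Delta q=\operatorname{div}(\partial_iq_j-\partial_jq_i)_{ij}.
$$
If $\Delta q$ is supported in $\omega'$, then $Dq$ is a potential flow outside $\omega'$. For $W=Dq$, the terms added in (2.5) are a gradient plus a force supported in $\omega'$. So potential drifts can be produced by the control. However, they cannot vanish near the wall unless they are trivial, and this is what creates boundary layers.

Fix $R,\delta,\tau$. We call a pair $(U,F)$, made of a drift and a program, *good* if there are $C>0$ and $\delta'<\delta$ such that, for all $s,y_0,h$ as in Theorem 2.3, the solution of (2.4) with $f=F(s,t,v)+h$ exists on $[0,\tau]$ and satisfies
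$$
\|v\|_{L^6((0,\tau)\times\Omega)}\le C,\qquad\|v(\tau)\|\le\delta'+\mathbf 1_{s<1}\|y_0\| .
$$
By the estimate (2.2), to which the drift adds a term $C\|v\|^2$, these solutions are then uniformly bounded in $L^\infty_tV\cap L^2_tH^2$.

**Proposition 2.4.** *For $\tau$ small enough, there is a good pair $(U,F)$ with $U$ a drift in $\Omega'$ and $F$ localized.*

### 2.4. Well-prepared oscillations

It remains to remove the drift. We do so one ball at a time, replacing it by rapidly oscillating potential flows whose Stokes drift [CrL] is the required field. As in the well-prepared dissipation method of [Ma, CMS, LSZ], we impose many vanishing moments in order to gain decay. In those papers the moments are taken in the boundary layer variable and the decay is in time. Here they are multipole moments and the decay is in space.

**Proposition 2.5.** *There is $\rho_*\in(1,2)$ with the following property. Let $O\subset\Omega'$ be a connected open set containing $\omega'$, and assume that $\overline B(x_0,\rho)\subset O$ and $B(x_0,4\rho)\subset\Omega'$. Let $U$ be a drift in $O\cup B(x_0,\rho_*\rho)$. Then there are drifts $U_n$ in $\Omega'$ whose flows converge to that of $U$ in $C^3(\overline\Omega)$, uniformly in $(s,t)$, and such that*
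$$
U_n=U_n'+Dq_n+E_n,\qquad(1+\|U_n\|_{L^\infty})\,\|E_n\|_{C^2([0,1]\times[0,\tau]\times\overline\Omega)}\to0 .\tag{2.6}
$$
*Here $U_n'$ is a drift in $O$, $q_n$ is smooth and compactly supported in $(0,1]\times(0,\tau/2)\times\overline\Omega$, and $\Delta q_n$ is supported in $\omega'$.*

The use of Runge's theorem to steer a fluid by potential flows comes from [GH]. The successive enlargement of the available controls by fast oscillations is in the spirit of [AS]. Generating localized objects from products of harmonic functions is an idea from inverse problems, see [DKSU].

## 3. Well-prepared oscillations: proof of Proposition 2.5

We write $[A,B]:=A\cdot\nabla B-B\cdot\nabla A$. Let $\alpha\in(0,1/2)$ be a small number, to be fixed in Section 3.4, and let $\rho_*:=(1-\alpha)^{-1/2}$. After a translation and a dilation we may assume that $x_0=0$ and $\rho=1$. Fix a smooth radial function $\chi$, equal to $1$ for $1\le|x|\le2$ and supported in $\{1-\alpha<|x|<3\}$.

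### 3.1. Brackets of multipoles

For an integer $k\ge d$, let $\mathcal H_k$ be the space of harmonic functions on $\mathbb R^d\setminus\{0\}$ which are homogeneous of degree $-k$. We give it the scalar product of $L^2(\mathbb S^{d-1})$. For $a\in\mathcal H_k$ set
$$
q_a:=-\frac1{k+2-d}\Big(xa+\frac{\nabla(|x|^2a)}{2k-d}\Big),\qquad X_a:=D(\chi q_a)\in\mathcal D(\Omega').
$$
We have $\Delta(xa)=2\nabla a$, $\Delta(|x|^2a)=(2d-4k)a$ and $D(xa)=-(k+2-d)\nabla a$. Since $D$ annihilates gradients, it follows that
$$
\Delta q_a=0\quad\text{and}\quad Dq_a=\nabla a\quad\text{in }\mathbb R^d\setminus\{0\}.
$$
Let $J$ be the generator of the rotations in a coordinate plane. The operator $L:=Jx\cdot\nabla$ is antisymmetric on $\mathcal H_k$. Let $(a_j)$ be an orthonormal basis of $\mathcal H_k$.

**Lemma 3.1.** *The field $Y_k:=\sum_j[X_{a_j},X_{La_j}]$ is a radial function times $Jx$. For $1\le|x|\le2$ it equals $\gamma_k|x|^{-2k-4}Jx$, with $\inf_k|\gamma_k|>0$.*

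*Proof.* The field $Y_k$ can be defined for every antisymmetric matrix $J$. It is linear in $J$, independent of the basis, and equivariant under $O(d)$. So, for fixed $x\ne0$, the linear map $J\mapsto Y_k(x)$ commutes with the stabilizer $O(d-1)$ of $x$. The only irreducible component common to the antisymmetric matrices and to $\mathbb R^d$ is $x^\perp$. Hence $Y_k(x)$ is a multiple of $Jx$, with a coefficient depending only on $|x|$.

The same argument and homogeneity give
$$
\beta:=\sum_j(a_j\nabla La_j-La_j\nabla a_j)=c_k|x|^{-2k-2}Jx .
$$
We multiply by $Jx$ and integrate over the unit sphere:
$$
c_k\int_{\mathbb S^{d-1}}|Jx|^2=-2\sum_j\|La_j\|^2_{L^2(\mathbb S^{d-1})}\le-2 .
$$
The last inequality holds because $L$ has the eigenvalue $i(k+2-d)$.

For harmonic $a$ and $b$ we have $\Delta(a\nabla b-b\nabla a)=2[\nabla a,\nabla b]$. So $Y_k=\Delta\beta/2$ for $1\le|x|\le2$, which gives $\gamma_k=(k+1)(2k+2-d)c_k$. ∎

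### 3.2. Vanishing moments

**Lemma 3.2.** *There is $\epsilon=\epsilon(\alpha)$, tending to $0$ with $\alpha$, such that the following holds for $\alpha$ small. Let $G\in C_c^\infty([0,\rho_*^2))$ and $W:=G(|x|^2)Jx$. For all large $n$ there are $W_n\in\mathcal D(O)$ and $A_i,B_i\in\mathcal D(\Omega')$, $1\le i\le I_n$, such that:*

(i) *$W_n+\sum_i[A_i,B_i]\to W$ in $C^4(\overline\Omega)$;*

(ii) *$I_n$ and the $C^8$ norms of $W_n$, $A_i$, $B_i$ are at most $Ce^{\epsilon n}$;*

(iii) *each $A_i$ and each $B_i$ is a sum $U'+Dq+E$, where $U'\in\mathcal D(O)$, $q\in C^\infty(\overline\Omega)$, $\Delta q$ is supported in $\omega'$, and $\|E\|_{C^2(\overline\Omega)}\le Ce^{-n/2}$.*

*Proof.* The function $z\mapsto G(1/z)$ is smooth on $[0,1]$ and vanishes on $[0,1-\alpha]$. Its Bernstein polynomials
$$
b_n(z):=\sum_{j=1}^nG(n/j)\binom nj z^j(1-z)^{n-j}=\sum_jc_{n,j}z^j
$$
converge to it in $C^4([0,1])$. Only the powers $(1-\alpha)n\le j\le n$ occur, and
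$$
\sum_j|c_{n,j}|\le\|G\|_{L^\infty}\sum_{i\le\alpha n}\binom ni2^i\le\|G\|_{L^\infty}(2e/\alpha)^{\alpha n}.
$$
We take for $(A_i,B_i)$ the pairs $(c_{n,k+2}\gamma_k^{-1}X_{a_j},\,X_{La_j})$, where $(1-\alpha)n\le k+2\le n$ and $(a_j)$ is the basis of $\mathcal H_k$. The dimension of $\mathcal H_k$, and the derivatives of $a_j$ of any fixed order on the unit sphere, are bounded by powers of $k$. Also $|x|^{-k}\le(1-\alpha)^{-n}$ on the support of $\chi$. This gives (ii) for $I_n$, $A_i$ and $B_i$. On $\{|x|\ge2\}$ we gain a factor $2^{-k}$. As $\log2>1/2$, the $C^8$ norms of $A_i$ and $B_i$ on this set are $O(e^{-n/2})$ when $\alpha$ is small.

By Lemma 3.1, $\Sigma_n:=\sum_i[A_i,B_i]$ is a radial function times $Jx$, and it equals $b_n(|x|^{-2})Jx$ for $1\le|x|\le2$. Hence $\Sigma_n\to W$ in $C^4(\{|x|\ge1\})$. Let $\zeta$ be a radial cut-off function, equal to $1$ on $\overline B(0,1)$ and supported in a ball contained in $O$. Set $W_n:=\zeta(W-\Sigma_n)$. This field has the form $J\nabla\psi=\operatorname{div}(\psi J)$, with $\psi$ smooth, radial and supported in that ball. So $W_n\in\mathcal D(O)$. Now (i) holds, and so does (ii) after enlarging $\epsilon$.

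We turn to (iii). Take a connected open set $O_1\Subset O$ containing $\overline B(0,1)$ and a point $x_*\in\omega'$. Take $\chi_O\in C_c^\infty(O)$ equal to $1$ near $\overline{O_1}$. We use the harmonic Runge theorem in its pole-pushing form [AG, Section 2.6]: a function harmonic outside one point of a connected open set can be approximated, with all its derivatives, on compact sets disjoint from the closure of that set, by functions harmonic outside any other given point of it.

We apply this to the components of $q_a$, and modify the approximation near $x_*$. We obtain $q\in C^\infty(\overline\Omega)$ with $\Delta q$ supported in $\omega'$, and with $q-q_a$ as small as we like in $C^4$ on the support of $1-\chi_O$ in $\overline\Omega$. Then
$$
X_a=D\big(\chi_O(\chi q_a-q)\big)+Dq+D\big((1-\chi_O)(\chi q_a-q)\big).
$$
On the support of $1-\chi_O$, the difference $\chi q_a-q_a$ vanishes unless $|x|\ge2$. So the last term gains the factor $2^{-k}$ as above, and (iii) follows. ∎

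### 3.3. Density

Lemma 3.2 also applies with any center $x_1$ close enough to $0$. It therefore covers the fields $J\nabla\psi$ with $\psi(x)=G(|x-x_1|^2)$ and $G\in C_c^\infty([0,\rho_*^2))$.

Let $\mathcal X$ be the closure in $C^5(\overline\Omega)$ of the span of these functions $\psi$. Differentiating with respect to $x_1$, we see that $\mathcal X$ contains $\partial^\gamma\big(G(|x|^2)\big)$ for every multi-index $\gamma$. This function equals $(2x)^\gamma G^{(|\gamma|)}(|x|^2)$, plus polynomials of lower degree multiplied by derivatives of $G$. Every element of $C_c^\infty([0,\rho_*^2))$ is the derivative of another one. By induction on the degree, $\mathcal X$ contains $P(x)G(|x|^2)$ for every polynomial $P$. By the Weierstrass theorem, $\mathcal X\supset C_c^\infty(B(0,\rho_*))$.

We split the potential $\Xi$ of $U$ by a partition of unity, and approximate by finite sums of tensor products in $(s,t)$ and $x$. This shows that $U$ is a limit, in $C^4_x$ and uniformly in $(s,t)$, of drifts
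$$
U^O+\sum_lp_l(s,t)W^l(x).\tag{3.1}
$$
Here $U^O$ is a drift in $O$, the sum is finite, $p_l\in C_c^\infty((0,1]\times(0,\tau/2))$, and each $W^l$ is covered by Lemma 3.2. The flows then converge in $C^3$. By a diagonal argument, we may assume that $U$ has the form (3.1).

### 3.4. Averaging

The following computation is classical, see [KJ], but we need to follow the constants. We apply Lemma 3.2 to each $W^l$, and number all the resulting pairs $(A_i,B_i)$ consecutively by $i\ge1$. Let $\hat p_i$ be the function $p_l$ attached to the $i$-th pair. Let $\tilde p\in C_c^\infty((0,1]\times(0,\tau/2))$ equal $1$ on the supports of all the $p_l$. With $\nu:=e^{n/10}$, set
$$
U_n:=\mathcal U+\mathcal Z,\qquad\mathcal U:=U^O+\sum_lp_lW^l_n,\qquad
\mathcal Z:=\sum_i\sqrt{2i\nu}\,\big(\hat p_i\cos(i\nu t)A_i+\tilde p\sin(i\nu t)B_i\big),
$$
$$
\xi:=\sum_i\sqrt{2/(i\nu)}\,\big(\hat p_i\sin(i\nu t)A_i-\tilde p\cos(i\nu t)B_i\big).
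$$
We denote by $r_n$ any term bounded in $C^4_x$ by $Ce^{C_1\epsilon n}\nu^{-1/2}$, where $C_1$ is an absolute constant. We now fix $\alpha$ so that $C_1\epsilon<1/40$. Thus $r_n\to0$.

By Lemma 3.2(ii), $\xi=r_n$ and $\partial_t\xi=\mathcal Z+r_n$. By Taylor's formula, the change of variables $x=x'+\xi(t,x')$ turns the equation $\dot x=U_n(t,x)$ into
$$
\dot x'=(\mathcal U+\xi\cdot\nabla\mathcal Z+r_n)(t,x').
$$
The field $\xi\cdot\nabla\mathcal Z$ is a trigonometric polynomial in $\nu t$. Its coefficients depend on $(s,t,x)$ but not on $\nu$, and its mean is $\sum_i\hat p_i[A_i,B_i]$. Integrating the other modes, we write their sum as $\partial_t\xi_2+r_n$, where $\xi_2$ is bounded in $C^5_x$ by $Ce^{C_1\epsilon n}\nu^{-1}$. The second change of variables $x'=x''+\xi_2(t,x'')$ leaves the field
$$
\mathcal U+\sum_i\hat p_i[A_i,B_i]+r_n .
$$
By Lemma 3.2(i), this field converges to $U$ in $C^4_x$. Both changes of variables tend to the identity in $C^4$, and they equal the identity at $t=0$. Hence the flows converge in $C^3$, uniformly in $(s,t)$.

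Finally, Lemma 3.2(iii) gives the decomposition (2.6), with
$$
(1+\|U_n\|_{L^\infty})\|E_n\|_{C^2}\le Ce^{C_1\epsilon n}\nu^3e^{-n/2}\to0 .
$$
This proves Proposition 2.5. ∎

## 4. Estimates of the remainder

The drifts are very large, so we need estimates which involve only their flows. We obtain them by duality, as in the theory of very weak solutions [Am]. Throughout this section $\tau\le1$ and the parameter $s$ is omitted.

### 4.1. Transported test functions

Let $\Phi$ be the flow of a drift in $\Omega'$, and set $S(t)\varphi:=(\nabla\Phi(t)\,\varphi)\circ\Phi(t)^{-1}$. The map $\Phi(t)$ preserves volume, and it is the identity on $B_0$ and near $\partial\Omega$. So $S(t)$ preserves the divergence-free condition, the no-slip condition, and the quantities $\langle\varphi,e_i\rangle$.

Let $\mathbb Y$ be the space of divergence-free fields
$$
\varphi\in W^{1,6/5}(0,\tau;L^{6/5})\cap L^{6/5}(0,\tau;W^{2,6/5}\cap W_0^{1,6/5}),\qquad\varphi(\tau)=0 .
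$$
Let $\mathbb Y_0$ be the subspace of those which are orthogonal to $e_1$ and $e_2$ at all times. For $d\le3$, the parabolic Sobolev embeddings give
$$
\sup_t|\varphi(t)|_{4/3}+\|\nabla\varphi\|_{L^{3/2}_{t,x}}+\|\varphi\|_{L^{6/5}_tH^1_x}\le C\|\varphi\|_{\mathbb Y}.\tag{4.1}
$$
For $\varphi\in\mathbb Y_0$, define
$$
\mathcal E_\Phi(v,f;\varphi):=\langle y_0,\varphi(0)\rangle+\int_0^\tau\Big(\langle v,S\partial_t\varphi+\Delta S\varphi\rangle+\langle v\otimes v,\nabla S\varphi\rangle+\langle f,S\varphi\rangle\Big)dt .
$$
We have
$$
\partial_t(S\varphi)=S\partial_t\varphi-[U,S\varphi]\qquad\text{and}\qquad\langle\mathcal C(v)U,S\varphi\rangle=-\langle v,[U,S\varphi]\rangle .
$$
So the drift cancels out. A strong solution of (2.4) on $[0,t_1]$ satisfies $\mathcal E_\Phi(v,f;\varphi)=0$ for all $\varphi\in\mathbb Y_0$ vanishing after $t_1$.

We call a family of flows *tame* if it is bounded in $L^\infty_tC^3_x$ and if, for each $\eta>0$, there is $N$ such that each flow admits a partition of $[0,\tau]$ into at most $N$ intervals on which its oscillation in $C^3$ is at most $\eta$. This notion is insensitive to the speed of the flows.

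**Lemma 4.1.** *Let $\Phi$ belong to a tame family, let $t_1\le\tau$, and let $\zeta\in L^{6/5}((0,t_1)\times\Omega)$. There are $\varphi\in\mathbb Y$, vanishing after $t_1$, and $\nabla\pi\in L^{6/5}_{t,x}$ such that*
$$
-S\partial_t\varphi-\Delta S\varphi+\nabla\pi=\zeta\quad\text{on }(0,t_1),\qquad\|\varphi\|_{\mathbb Y}\le C\|\zeta\|_{L^{6/5}} .
$$
*The constant depends only on the family.*

*Proof.* We use the maximal regularity of the Stokes system with no-slip condition [So, GS]. On time intervals of length at most $1$, the norms of $\partial_t\varphi$, $\nabla^2\varphi$ and $\nabla\pi$ in $L^{6/5}_{t,x}$, and the supremum in time of the norm of $\varphi$ in the trace space, are bounded by the $L^{6/5}$ norm of the source and the trace norm of the datum. The trace space consists of the divergence-free fields of $W^{1/3,6/5}$ which are tangent to $\partial\Omega$. The operators $S(t)^{\pm1}$ are uniformly bounded on it.

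Let $I$ be an interval of the partition and let $t_I\in I$. Set $\Psi:=\Phi(t)\circ\Phi(t_I)^{-1}$, let $S_\Psi$ be the associated operator, and let $\tilde\varphi:=S(t_I)\varphi$. On $I$, the equation reads
$$
-\partial_t\tilde\varphi-S_\Psi^{-1}\Delta S_\Psi\tilde\varphi+(\nabla\Psi^T\nabla\Psi)^{-1}\nabla(\pi\circ\Psi)=S_\Psi^{-1}\zeta .
$$
Since $\|\Psi-\mathrm{Id}\|_{C^3}\le C\eta$, its coefficients differ from those of the backward Stokes system by $O(\eta)$ in $L^\infty$. For $\eta$ small, it is solvable by a Neumann series, with the same estimate. We solve successively on the $N$ intervals, going backward from $t_1$. ∎

### 4.2. The nonlinear estimate

**Proposition 4.2.** *Let $\Phi$ belong to a tame family, and let $M,L>0$. There are $\kappa_0,C>0$, depending only on the family, $M$ and $L$, with the following property. Let $\kappa\le\kappa_0$, and let $v_a$, with values in $H_0$, and $f_a$ satisfy*
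$$
\|v_a\|_{L^6_{t,x}}\le M,\qquad|\mathcal E_\Phi(v_a,f_a;\varphi)|\le\kappa\|\varphi\|_{\mathbb Y}\quad\text{for all }\varphi\in\mathbb Y_0 .
$$
*Let $v$ be a strong solution of (2.4) on $[0,t_1]$, and let $r:=v-v_a$. If*
$$
\|f-f_a\|_{L^1(0,t;L^4)}\le\kappa+L\|r\|_{L^1(0,t;L^6)}\quad\text{for all }t\le t_1,
$$
*then $\|r\|_{L^6((0,t_1)\times\Omega)}\le C\kappa$.*

*Proof.* Let $t\le t_1$ and $\zeta\in L^{6/5}((0,t)\times\Omega)$, and let $\varphi$ be given by Lemma 4.1 on $(0,t)$. We use the test function
$$
\varphi^\flat:=\varphi-\sum_i\langle\varphi,e_i\rangle e_i\in\mathbb Y_0 .
$$
The remainder $r$ is orthogonal to gradients and to the $e_i$, and $Se_i=e_i$. Hence
$$
\int_0^t\langle r,\zeta\rangle=-\int_0^t\langle r,S\partial_t\varphi^\flat+\Delta S\varphi^\flat\rangle-\sum_i\int_0^t\langle\varphi,e_i\rangle\langle r,\Delta e_i\rangle .
$$
We express the first integral on the right by subtracting $\mathcal E_\Phi(v_a,f_a;\varphi^\flat)$ from $\mathcal E_\Phi(v,f;\varphi^\flat)=0$. Set $X(t):=\|r\|_{L^6((0,t)\times\Omega)}$. By (4.1) and duality,
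$$
X(t)\le C\Big(\kappa+X(t)^2+\big\||v_a||r|\big\|_{L^3((0,t)\times\Omega)}+(1+L)\|r\|_{L^1(0,t;L^6)}\Big).
$$
We cut $[0,\tau]$ into intervals $I$ on which
$$
\|v_a\|_{L^6(I\times\Omega)}+(1+L)|I|^{5/6}\le\frac1{2C} .
$$
Their number depends only on $C$, $M$ and $L$. On such an interval, with left endpoint $t'$, Hölder's inequality gives
$$
X(t)\le C'\big(\kappa+X(t')+X(t)^2\big).
$$
We conclude by continuity and induction on the intervals. ∎

**Lemma 4.3.** *Let $v$ and $v_a$ be strong solutions of (2.1) on $[\tau/2,\tau]$ with the same force. Then*
$$
\|v(\tau)-v_a(\tau)\|\le C\|v-v_a\|_{L^6((\tau/2,\tau)\times\Omega)},
$$
*where $C$ depends only on $\tau$ and on bounds for $\|v\|_{L^6_{t,x}}$, $\|v_a\|_{L^6_{t,x}}$ and $\|v_a\|_{L^2_tH^2}$.*

*Proof.* Testing the equation of $r=v-v_a$ with $r$ and with $A_0r$, we get
$$
\frac d{dt}|r|^2+\|r\|^2\le C|v_a|_6^4|r|^2,\qquad\frac d{dt}\|r\|^2\le C\big(|v|_6^4+\|v_a\|_{H^2}^2\big)\|r\|^2 .
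$$
We integrate the first inequality from a time in $[\tau/2,3\tau/4]$ at which $|r|^2$ is at most its mean over that interval. We then integrate the second from a time in $[3\tau/4,\tau]$ at which $\|r\|^2$ is at most its mean. ∎

## 5. Proof of Theorem 2.3

### 5.1. A fast flush: proof of Proposition 2.4

Let $\tau\le\min(1,\delta^2/128)$ be so small that, by (2.2), the solutions of (2.1) with $|f|\le1$ and data of norm at most $R$ exist for a time $\tau$, and $\|y\|^2$ increases by at most $\delta^2/16$ on any subinterval.

Let $v^*$ be the solution with force $h$ which starts from $w^*$, $\|w^*\|\le R$, at a time $\varepsilon<\tau/2$. Then
$$
\|v^*(\tau)\|\le\|w^*\|+\delta/4,\qquad\text{and}\qquad\|v^*(\tau)\|\le\delta/2\quad\text{if }|w^*|\le\tau .\tag{5.1}
$$
Indeed, if $|w^*|\le\tau$, the energy identity gives $\int\|v^*\|^2dt\le4\tau^2$. So $\|v^*\|^2\le8\tau$ at some time in $[\tau/2,\tau]$.

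Let $(E_k)$ be an orthonormal basis of $V_0$ made of smooth compactly supported fields. Set $E_k^*:=A_0E_k$, which is again smooth and compactly supported. Then $\langle y,E_k^*\rangle$ is the $k$-th coordinate of $y$ in this basis. Since $V_0$ embeds compactly in $H_0$, there is $k_0$ such that
$$
\Big|y-\sum_{k\le k_0}\langle y,E_k^*\rangle E_k\Big|\le\tau/2\quad\text{whenever }\|y\|\le R .\tag{5.2}
$$

• *Moving small balls.* Let $x_1\in\Omega'$, and let $x(r)$, $0\le r\le1$, be a smooth path in $\Omega'$ from $x_1$ to a point of $\omega'$. For a constant vector $c$, the antisymmetric matrix $(d-1)^{-1}(c_ix_j-c_jx_i)$ has divergence $c$. We take $c=\dot x(r)$, center this matrix at $x(r)$, and cut it off. We obtain fields of $\mathcal D(\Omega')$ whose flow $\Psi^r$ translates a small ball around $x_1$ along the path, into $\omega'$.

Since $\Omega=\omega\cup\Omega'$, a partition of unity gives, for each $E=E_k$, a finite decomposition $E=\sum_i\psi_i$ and such flows $\Psi_i^r$, with $\Psi_i^1(\operatorname{supp}\psi_i)\subset\omega$. For the pieces already supported in $\omega$ we take $\Psi_i^r=\mathrm{Id}$. The field
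$$
\tilde\psi_i:=\big((\nabla\Psi_i^1)^{-T}\psi_i\big)\circ(\Psi_i^1)^{-1}
$$
is supported in $\omega$. It satisfies $\langle\tilde\psi_i,S\varphi\rangle=\langle\psi_i,\varphi\rangle$ whenever $\Phi=\Psi_i^1$.

• *The elementary operation.* Set $c_i:=\langle\psi_i,E_k^*\rangle$. Choose $\varrho\in(0,1)$ with $\varrho\sum_i|c_i|\le1/2$ for all $k\le k_0$. Let $s_1,s_2:[0,1]\to[0,1]$ be smooth, with $s_1=0$ near $0$, $s_1=1$ on the support of $s_2$, and $s_2(1)=1$. For each $i$ in turn we perform three steps.

1. We move the flow from $\mathrm{Id}$ to $\Psi_i^{s_1(s)}$ along $\Psi_i^r$, with no force.
2. We hold the flow fixed while a smooth function $\gamma_i(t)$ increases from $0$ to $1$, and we apply the force
$$
F(s,t,v)=-\frac{s_2\varrho\,\gamma_i'(t)}{1-s_2\varrho\sum_jc_j\gamma_j(t)}\,\langle v,S(t)E_k^*\rangle\,\tilde\psi_i .
$$
3. We move the flow back to $\mathrm{Id}$, with no force.

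Define $w(t)\in H_0$ by $\langle w,\varphi\rangle=\langle v,S\varphi\rangle$ for all $\varphi\in H_0$. If the viscous term, the nonlinear term and $h$ are dropped from (2.4), then $w$ solves a linear differential equation, whose solution starting from $w_0$ is
$$
w(t)=w_0-s_2\varrho\,\langle w_0,E_k^*\rangle\sum_j\gamma_j(t)\,\Pi\psi_j .
$$
So the operation multiplies the $k$-th coordinate by $1-s_2\varrho$, and leaves the others unchanged.

We repeat it $N$ times for each $k\le k_0$, and compress the whole sequence into the time interval $(0,\varepsilon)$. This defines $U$ and a localized program $F$. The flows form a tame family as $s$ and $\varepsilon$ vary.

Let $w^0(t)$ be the solution of the linear equation with $w^0(0)=y_0$, and let $w^*:=w^0(\varepsilon)$. Then $w^*\in V_0$ and $\|w^*\|\le\|y_0\|$. By (5.2), we can fix $N$ so that $|w^*|\le\tau$ when $s=1$.

• *The approximate solution.* On $[0,\varepsilon]$, let $v_a(t)\in H_0$ be defined by $\langle v_a,S\varphi\rangle=\langle w^0,\varphi\rangle$ for all $\varphi\in H_0$. It is bounded in $L^\infty_tL^6$, uniformly in $\varepsilon$. On $[\varepsilon,\tau]$, let $v_a:=v^*$. Set $f_a:=F(s,t,v_a)+h$.

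In $\mathcal E_\Phi(v_a,f_a;\varphi)$, everything cancels except the contributions of $\Delta S\varphi$, $v_a\otimes v_a$ and $h$ on $[0,\varepsilon]$. By (4.1), these are $O(\varepsilon^{1/6})\|\varphi\|_{\mathbb Y}$.

Now let $v$ be the exact solution, and suppose that $\|v\|_{L^6((0,t_1)\times\Omega)}\le1$ for some $t_1\le\varepsilon$. The numbers $\langle v,SE_k^*\rangle$, $k\le k_0$, solve the same linear system as the numbers $\langle w^0,E_k^*\rangle$, up to a source $O(1+|v|^2)$. The coefficients of this system are $O(1/\varepsilon)$, and the source is $O(\varepsilon^{2/3})$ in $L^1(0,t_1)$. By Gronwall's lemma, the two families of numbers differ by $O(\varepsilon^{2/3})$. Hence
$$
\|f-f_a\|_{L^1(0,t_1;L^4)}=O(\varepsilon^{2/3}).
$$
Proposition 4.2 then gives $\|v\|_{L^6((0,t_1)\times\Omega)}=O(\varepsilon^{1/6})$. By continuity, for $\varepsilon$ small, $v$ exists on $[0,\varepsilon]$ and these estimates hold with $t_1=\varepsilon$.

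After time $\varepsilon$ we have $f=f_a$. By Proposition 4.2 again, $v$ exists on $[0,\tau]$ and $\|v-v_a\|_{L^6_{t,x}}=O(\varepsilon^{1/6})$. All the bounds are uniform in $s$, $y_0$ and $h$. By Lemma 4.3 and (5.1), the pair $(U,F)$ is good for $\varepsilon$ small. ∎

### 5.2. Removing the drift from a ball

**Lemma 5.1.** *Let $O$, $x_0$, $\rho$ be as in Proposition 2.5. Suppose that there is a good pair $(U,F)$, with $F$ localized and $U$ a drift in $O\cup B(x_0,\rho_*\rho)$. Then there is such a pair with a drift in $O$.*

*Proof.* Take $U_n=U_n'+Dq_n+E_n$ from Proposition 2.5. The flows $\Phi_n$ are equicontinuous in $C^3$, so they form a tame family. Let $v$ be the solution associated with $(U,F)$, and let $f_a:=F(s,t,v)+h$. Let $v_n$ solve (2.4) with drift $U_n$ and force
$$
f_n:=F(s,t,v_n)+h-\partial_tE_n-\mathcal C(E_n)(v_n+U_n)+\Delta E_n .
$$
We claim that, uniformly in $s$, $y_0$ and $h$,
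$$
|\mathcal E_{\Phi_n}(v,f_a;\varphi)|=|\mathcal E_{\Phi_n}(v,f_a;\varphi)-\mathcal E_\Phi(v,f_a;\varphi)|\le o(1)\|\varphi\|_{\mathbb Y}.\tag{5.3}
$$

To see this, we change variables by $\Phi_n$ and by $\Phi$ in the terms containing $v$. The coefficients which appear involve at most three space derivatives of the flows, so they converge uniformly. By interpolation, $v$ is bounded in $L^6_tH^{4/3}_x\subset L^6_tW^{1/3,6}_x$. Hence $v\circ\Phi_n-v\circ\Phi\to0$ in $L^6_{t,x}$, uniformly. For the remaining term, $f_a$ is bounded in $L^\infty_tL^2$, and $|(S_n-S)\varphi|\le o(1)\|\varphi\|_{H^1}$. With (4.1), this proves (5.3).

By (2.6), $|f_n-f_a|_4\le o(1)+L|v_n-v|_6$, with $L$ independent of $n$. We apply Proposition 4.2 with $v_a=v$, and then Lemma 4.3. For large $n$, the solution $v_n$ exists on $[0,\tau]$, and
$$
v_n\to v\quad\text{in }L^6_{t,x},\qquad v_n(\tau)\to v(\tau)\quad\text{in }V,
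$$
uniformly in $s$, $y_0$ and $h$.

Fix a large $n$. Set $W:=U_n-U_n'=Dq_n+E_n$ and $P:=-\Delta q_n$. We apply (2.5). The terms containing $E_n$ cancel, and $Dq_n-P$ is a gradient. So $v':=v_n+W$ solves (2.4) with drift $U_n'$ and force $F'(s,t,v')+h$, where
$$
F'(s,t,v'):=F(s,t,v'-W)+\partial_tP+\mathcal C(P)(v'+U_n')-\Delta P .
$$
This is a localized program. Since $W$ vanishes at $t=0$ and at $t=\tau$, the pair $(U_n',F')$ is good. ∎

### 5.3. End of the proof

Call a set *attainable* if it is obtained from $\omega'$ by finitely many steps $O\mapsto O\cup B(x_0,\rho_*\rho)$, where $\overline B(x_0,\rho)\subset O$ and $B(x_0,4\rho)\subset\Omega'$. Attainable sets are open and connected, and the union of two of them is attainable. Let $O_\infty$ be the union of all of them.

Suppose that $O_\infty\neq\Omega'$. Since $\Omega'$ is connected, $O_\infty$ has a boundary point in $\Omega'$. Take $x_0\in O_\infty$ close to that point, and let $\rho'$ be the distance from $x_0$ to the complement of $O_\infty$. Then $B(x_0,4\rho')\subset\Omega'$. For $\rho\in(\rho'/\rho_*,\rho')$, the compact ball $\overline B(x_0,\rho)$ lies in an attainable set. So $B(x_0,\rho_*\rho)\subset O_\infty$, which contradicts the definition of $\rho'$.

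The drift of Proposition 2.4 is therefore a drift in an attainable set. Applying Lemma 5.1 finitely many times, we obtain a good pair whose drift is in $\omega'$. We remove this last drift by (2.5) with $W=U$, which only adds a force supported in $\omega'$. This gives a good pair $(0,F)$ with $F$ localized, and proves Theorem 2.3. ∎

## 6. Proof of Theorem 1.1

Set $T_0:=\min(1,T/21)$, and take $\delta$, $\mu$, $g$, $f_{\rm loc}$ from Theorem 2.2. Running through a list of controllers until one of them works is reminiscent of universal adaptive control [Mår]. Here this has to be done in bounded time, continuously, and without blow-up.

### 6.1. The sequence of programs

Set $M_0:=1$. For $n\ge1$, let $R_n:=M_{n-1}+n+1$, and let $\tau_n$, $M_n$, $F_n$ be given by Theorem 2.3 for $R_n$ and $\delta$. We require that $\tau_n\le2^{-n-2}T_0$. We also require that $\tau_n$ be so small that a solution of (2.1) with $|f|\le1$ cannot pass from $\|y\|\le R_n-1$ to $\|y\|>R_n$ within a time $\tau_n$.

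The $n$-th cycle of the clock consists of three intervals:

- the *rest* interval $[3n,3n+1]$;
- the *arming* interval $[3n+1,3n+2]$;
- the *run* interval $[3n+2,3n+3]$.

We choose smooth functions of $\theta\in\mathbb R$ as follows.

- $\Theta_0\ge1/(8T_0)$ equals $1/\tau_n$ on $[3n+1,3n+3]$, and $\int_{\mathbb R}d\theta/\Theta_0\le T_0$.
- $M$ is nondecreasing, equals $1$ for $\theta\le4$, and equals $M_n$ on $[3n+2,3n+4]$.
- $a\ge0$ is supported in the arming intervals, with integral $1$ on each of them.
- $b_0$ takes values in $[0,1]$, is supported in the rest intervals, and equals $1$ on the middle half of each of them.

### 6.2. The feedback law

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,+\infty]$. On the $n$-th run interval set
$$
F:=F_n\big(\vartheta(\sigma-4),\,\tau_n(\theta-3n-2),\,y\big),
$$
and set $F:=0$ for the other values of $\theta$. The force is $f:=f_{\rm loc}+F$. By (2.2),
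$$
\frac d{dt}\|y\|^2\le\mathcal G:=C_0\big(\|y\|^6+(1+|F|)^2\big).
$$
With $\mu=\mu(y)$, define
$$
\beta:=\vartheta(2-\sigma)\,\vartheta(\mu-3),\qquad\chi:=\vartheta(\mu-2),\qquad b:=b_0(\theta)\,\vartheta(\mu),
$$
$$
\Theta:=(1-b)\Big(\Theta_0(\theta)+\vartheta\big(\|y\|-M(\theta)\big)\,\mathcal G\Big)+\frac b{8T_0}.
$$
The equation $m'=Z(y,m)$ is
$$
\begin{aligned}
\theta'&=(1-\beta)\,\Theta-\beta\,g^2(1+|m|)\,\theta,\\
\sigma'&=(1-\chi)\,a(\theta)\,\Theta\,(6-\sigma)(1+|6-\sigma|)-\chi\,\max\big(b_0(\theta),\vartheta(4-\sigma)\big)\,g^2(1+|m|)\,\sigma .
\end{aligned}\tag{6.1}
$$
Thus the clock speeds up when $y$ is large, slows down in the rest intervals when $y$ is small, and returns to zero when $y$ is very small and the switch is off.

The maps $f$ and $Z$ are locally Lipschitz away from the origin, and bounded on bounded sets. On the set $\{\sigma\le1,\ \mu\ge4\}$, which is a neighborhood of the origin, the system is that of Theorem 2.2(c). So the map $K$ defined by (2.3) has the required regularity, and the third assertion of Theorem 1.1 holds.

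Each initial datum generates a unique maximal strong solution. It can be continued as long as $\|y\|+|m|$ stays bounded, by zero if it reaches the origin. By (6.1), $\sigma$ stays bounded and $\theta$ stays bounded from below.

### 6.3. Convergence in time $T$

Set $\mathcal T:=\{\sigma\le3,\ \mu\ge3\}$. Outside $\mathcal T$ we have $\beta=0$, and so $\theta'=\Theta\ge1/(8T_0)$.

**Step 1: a solution in $\mathcal T$ vanishes within a time $4T_0$.** In $\mathcal T$ we have $F=0$ and $\sigma'=-g^2(1+|m|)\sigma$. By Theorem 2.2(b), the set $\mathcal T$ is forward invariant, and $\|y\|\le1$ in it. The clock needs a time at least $4T_0$ to cross the middle half of a rest interval upward, so it cannot escape to infinity in finite time.

After a time $2T_0$ we have $\mu\ge4$. We also have $\sigma\le1$, since $\sigma'\le-\sigma(1+\sigma)/T_0$ when $\sigma>0$. Theorem 2.2(c) then applies.

In Steps 2 and 3 we follow the solution up to its first entry into $\mathcal T$.

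**Step 2: if $\|y\|\le R_n-1$ when $\theta=3n+1$, the solution enters $\mathcal T$ before $\theta=3n+4$.** The arming interval lasts at most $\tau_n$, and $F=0$ there. So $\|y\|\le R_n$ at its end. At that time there are two cases.

- If $\mu\ge2$, then $\|y\|\le\delta$.
- If $\mu<2$, then $\mu<2$ throughout the arming interval, by Theorem 2.2(b). So $\chi=0$, and $x:=6-\sigma$ solves $dx/d\theta=-a\,x(1+|x|)$. Since $\int a\,d\theta=1>\log2$, we have $x\le1$ at the end, that is $\sigma\ge5$.

We now consider the run interval. If $\sigma<4$ at its start, we are in the first case. Then $\sigma$ stays below $4$, so $F=0$ and $\mu\ge2$ persists.

If $\sigma\ge4$ at its start, then $\sigma$ is constant during the run, and $\theta'=1/\tau_n$ as long as $\|y\|\le M_n$. So $y$ is the solution of Theorem 2.3, with $s=\vartheta(\sigma-4)$ and $h=f_{\rm loc}$. In particular $\|y\|<M_n$ throughout. Either $\|y\|\le\delta$ at the start, or $s=1$. In both cases $\|y\|\le2\delta$ at the end.

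Thus $\mu\ge1$ when $\theta=3n+3$, and this persists in the next rest interval. Crossing the middle half of that interval would then take a time $4T_0$. After $2T_0$ of this time we have $\mu\ge4$. After a further time $T_0$ we have $\sigma\le1$. So the solution has entered $\mathcal T$.

**Step 3: the solution does not blow up, and it enters $\mathcal T$.** When $\|y\|\ge M(\theta)+1$, we have $b=0$ and $\theta'\ge\mathcal G$. Hence $d\|y\|^2/d\theta\le1$. Since $M$ is nondecreasing,
$$
\|y(t)\|^2\le\max\big(\|y(0)\|,\,M(\theta(t))+1\big)^2+\theta(t)-\theta(0).
$$
So $y$ stays bounded as long as $\theta$ does. A solution which never entered $\mathcal T$ would therefore pass through $\theta=3n+1$ for all large $n$. At these times,
$$
\|y\|\le M_{n-1}+1+\|y(0)\|+\sqrt{3n+1-\theta(0)}\le M_{n-1}+n=R_n-1
$$
for $n$ large. This contradicts Step 2.

**Step 4: the total time.** Before the entry into $\mathcal T$, the clock is increasing, and $\theta'\ge\Theta_0$ whenever $b=0$. So the times at which $b=0$ have total length at most $T_0$.

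Suppose that $b>0$ at some time in the $n$-th rest interval. Then $\mu\ge0$ until the end of this interval, so $\|y\|\le1\le R_n-1$ there. By Step 2, the solution enters $\mathcal T$ before the end of the next rest interval. Hence $b>0$ occurs in at most two rest intervals, and each of them lasts at most $8T_0$.

The solution therefore enters $\mathcal T$ before time $17T_0$. By Step 1 it vanishes after time $21T_0\le T$. With Lemma 2.1, this proves Theorem 1.1. ∎

## Appendix A. On the local stabilization: proof of Theorem 2.2

We follow the frequency Lyapunov method of [X], with two changes. We take the constraint $y\in H_0$ into account. We also choose the frequency as an implicit function of the state, in the manner of Korobov [Ko].

Let $A$ be the Stokes operator on $H$, and write $|\cdot|_\omega$ for the norm of $L^2(\omega)$. We use the spectral inequality of Chaves-Silva and Lebeau [CL]: there is $C_2$ such that
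$$
|z|^2\le C_2e^{C_2\ell}|z|_\omega^2\tag{A.1}
$$
for every linear combination $z$ of eigenfunctions of $A$ with eigenvalues at most $\ell^2$.

• *A family of quadratic forms.* For $\ell\in\mathbb R$ and a large constant $\Lambda$, let
$$
Q_\ell:=\exp\big(\Lambda(2\ell-\sqrt A)_+\big).
$$
Let $\ell\ge1$. On the eigenvalues at most $\ell^2$, we have $Q_\ell\le4e^{-\Lambda\ell}(Q_\ell-1)^2$. On the others, $Q_\ell\le\ell^{-2}AQ_\ell$. We apply (A.1), at frequency $2\ell$, to $(Q_\ell-1)z$. For $\Lambda$ large enough, we obtain
$$
\langle Q_\ell z,z\rangle\le\ell^{-2}\langle Az,Q_\ell z\rangle+\tfrac12\big(|Q_\ell z|_\omega^2+|z|^2\big).
$$
Since $|z|^2\le\langle Q_\ell z,z\rangle$, this gives
$$
\ell^2\langle Q_\ell z,z\rangle\le2\langle Az,Q_\ell z\rangle+\ell^2|Q_\ell z|^2_\omega .\tag{A.2}
$$

For $y\in H_0$, let $N_\ell(y)$ be the minimum of $\langle Q_\ell z,z\rangle$ over $z\in y+\operatorname{span}(e_1,e_2)$. Let $z=y+e$ be the minimizer. Then $Q_\ell z\in H_0$ and $|y|^2+|e|^2\le N_\ell(y)$. Set
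$$
k_\ell(y):=-\ell^2\mathbf 1_\omega Q_\ell z .
$$
At any time at which $y$ solves (2.1) with $f=k_\ell(y)$, we have, for fixed $\ell$,
$$
\tfrac12\partial_tN_\ell(y)=-\langle Az,Q_\ell z\rangle-\langle\Delta e,Q_\ell z\rangle-\ell^2|Q_\ell z|^2_\omega-\langle y\cdot\nabla y,\,e+(Q_\ell-1)z\rangle .
$$
The second term is at most $CN_\ell^{1/2}|Q_\ell z|_\omega$, because $e$ is supported in $\omega$. The last term is at most
$$
|y|^2\,\big|\nabla\big(e+(Q_\ell-1)z\big)\big|_\infty\le Ce^{3\Lambda\ell}N_\ell^{3/2}.
$$
By (A.2), for $\ell\ge\ell_*$ with $\ell_*$ large,
$$
N_\ell(y)\le e^{-8\Lambda\ell}\quad\Longrightarrow\quad\partial_tN_\ell(y)\le-\tfrac12\ell^2N_\ell(y).\tag{A.3}
$$
Below we increase $\ell_*$ as needed, depending on $T_0$.

• *The implicit frequency.* For $y\ne0$, the function $\ell\mapsto\log N_\ell(y)+8\Lambda\ell$ is Lipschitz, with slope between $8\Lambda$ and $10\Lambda$. Let $\lambda(y)$ be its zero. The function $\lambda$ is locally Lipschitz on $H_0\setminus\{0\}$, and it tends to $\lambda(0):=+\infty$ at the origin. By (A.3), at almost every time at which $f=k_{\lambda(y)}(y)$ and $\ell_*\le\lambda(y)<\infty$,
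$$
\frac d{dt}\lambda(y)\ge\frac{\lambda(y)^2}{20\Lambda}.\tag{A.4}
$$

Set
$$
\tilde\mu(y):=\min\Big(\lambda(y),\,-\frac{\log\|y\|}{2\Lambda}\Big),\qquad\ell_0:=\ell_*+1,\qquad\ell_1:=\ell_*+2 .
$$
Choose $\ell_2>\ell_1$ so large that, with $\delta:=e^{-2\Lambda\ell_2}$, the bound $\|y\|\le2\delta$ implies $\tilde\mu(y)\ge\ell_1$. Set $\ell_3:=\ell_2+1$ and $\ell_4:=\ell_2+2$. We define $\mu$ by composing $\tilde\mu$ with an increasing piecewise affine bijection of $\mathbb R$ which sends each $\ell_j$ to $j$. Then (a) holds.

Finally, with $\vartheta$ as in Section 6.2, set
$$
\mathcal L(m):=\max\big(\ell_4,-\log|m|\big),\qquad g:=\max\big(\ell_*,\min(\lambda(y),\mathcal L(m))\big),
$$
$$
f_{\rm loc}:=\vartheta\big(\lambda(y)-\ell_*+1\big)\,k_g(y).
$$
These maps are locally Lipschitz away from the origin. Wherever $f_{\rm loc}\ne0$ we have $g\le\lambda(y)+1$, and so $N_g(y)\le Ce^{-8\Lambda g}$. Hence
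$$
|f_{\rm loc}|\le Cg^2e^{-3\Lambda g}.\tag{A.5}
$$
Together with $g\le\mathcal L(m)$, this gives the bounds and limits stated in Theorem 2.2.

• *Proof of (b).* When $\ell_*\le\lambda(y)\le\ell_4$, we have $g=\lambda(y)$, whatever $m$ is. By (A.4), the sets $\{\lambda\ge\ell\}$, $\ell_0\le\ell\le\ell_4$, are forward invariant. Moreover, the level $\ell_4$ is reached from the level $\ell_0$ within a time $20\Lambda/\ell_*\le T_0$.

By (2.2), (A.5) and the Poincaré inequality, for $\ell\ge\ell_*$,
$$
g\ge\ell\quad\text{and}\quad e^{-2\Lambda\ell}\le\|y\|\le2e^{-2\Lambda\ell}\quad\Longrightarrow\quad\frac d{dt}\|y\|^2<0 .\tag{A.6}
$$
So the sets $\{\tilde\mu\ge\ell_j\}$ are forward invariant.

Once $\lambda(y)\ge\ell_4$, we have $|y|\le e^{-4\Lambda\ell_4}$ and $|f_{\rm loc}|\le e^{-2\Lambda\ell_4}$. By the energy identity, the integral of $\|y\|^2$ over the next interval of length $T_0$ is at most $2e^{-6\Lambda\ell_4}\le T_0e^{-4\Lambda\ell_4}$. So $\tilde\mu\ge\ell_4$ at some time of this interval, and hence afterwards.

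• *Proof of (c).* Now $g=\min(\lambda(y),\mathcal L(m))\ge\ell_4$. The equation for $m$ gives $|m|\le e^{-\ell_4}$ within a time
$$
\ell_4^{-2}\log(1+e^{\ell_4})\le T_0 .
$$
From then on, $\frac d{dt}\mathcal L(m)\ge g^2$ as long as $m\ne0$, and (A.4) holds whenever $\lambda(y)\le\mathcal L(m)$. Hence
$$
g'\ge\frac{g^2}{20\Lambda}\quad\text{almost everywhere, as long as }(y,m)\ne0 .
$$
So $g$ becomes infinite within a further time $T_0$. Since $\|y\|\le1$ and the force is bounded, the solution is strong up to that time, and it vanishes at that time.

By the monotonicity of $g$ and by (A.6), the sets
$$
\{\tilde\mu\ge\ell,\ |m|\le e^{-\ell}\},\qquad\ell\ge\ell_4,
$$
are forward invariant. They form a basis of neighborhoods of the origin in $V_0\times\mathbb R^2$. This gives the stability of the origin, and the uniqueness of the solution starting from it. ∎
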